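\documentclass[fleqn,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[title]{appendix}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\e}{{\epsilon}}
\newcommand{\loc}{{\mathrm{loc}}}
\newcommand{\D}{{\mathsf D}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\wall}{{\mathrm{wall}}}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\osc}{osc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title{Sharp uniform regularity for anisotropic equilibria of two-dimensional unit vector fields}
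\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For maps $u\colon\Omega\subset\R^2\to\mathbb S^1$, the energy
\[
E_\e(u)=\int_\Omega(\dv u)^2+\e(\curl u)^2\,dx
\]
is known to control half a derivative as $\e\to0$. We show that its minimizers, and all its smooth critical points of bounded energy, are far more regular. Locally and uniformly in $\e$, their energy density is bounded, $u$ is bounded in $C^{1/2}$, the full gradient $\nabla u$ in weak $L^2$, and $\dv u$ in $W^{1,1}$. For smooth Dirichlet data the first three bounds hold up to the boundary. Subsequences of minimizers therefore converge uniformly to minimizers of the limit problem, whose characteristics through almost every point are locally circular arcs, and the minimal energy converges at the rate $\e|\log\e|$. The regularity exponents and the rate are optimal. The proofs rest on the invariance of the Euler--Lagrange equation under M\"obius transformations, which holds for every $\e$.
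\end{abstract}

\section{Introduction}

Let $\Omega\subset\R^2$ be a bounded, connected and smooth open set. For $0<\e\le1$ and $u\in H^1(\Omega;\mathbb S^1)$, set
\begin{align}\label{eq:E}
E_\e(u)=\int_\Omega e_\e(u)\,dx\,,\qquad e_\e(u)=(\dv u)^2+\e(\curl u)^2\,.
\end{align}
The two terms measure the splay and the bend of a planar nematic liquid crystal, and $\e$ is the ratio of the corresponding Frank constants \cite{Virga}. Replacing $u$ with $u^\perp=iu$ exchanges the two terms, so all ratios are covered.

Bronsard, Golovaty, Lamy and Sternberg \cite{BGLS} raised the problem of describing the minimizers of $E_\e$ under a boundary condition as $\e\to0$. They asked in particular how singular a limit of minimizers can be, what its singularities cost, and how it relates to the functional
\[
E_0(u)=\int_\Omega(\dv u)^2\,dx\,.
\]
They proved that sequences of bounded energy are bounded in $B^{1/2}_{3,\infty,\loc}$, have compact traces, and cannot create jumps or vortices. Conversely, they showed that every $W^{1/2,4}$ unit field with square-integrable divergence is the limit of such a sequence. An energy bound thus provides half a derivative, and it does not provide continuity.

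To learn more about minimizers we use their Euler--Lagrange equation
\begin{align}\label{eq:EL}
u^\perp\cdot\nabla\dv u+\e\,u\cdot\nabla\curl u=0\,.
\end{align}
We call \emph{equilibrium} any smooth $\mathbb S^1$-valued solution of \eqref{eq:EL}. For fixed $\e$, the local phase of a minimizer with smooth Dirichlet data minimizes a scalar, uniformly elliptic functional of quadratic growth. It is therefore H\"older continuous, and then smooth, up to the boundary \cite{GG82,LU68}. Hence minimizers are equilibria. These classical estimates degenerate as $\e\to0$, because \eqref{eq:EL} loses ellipticity in a direction which depends on the solution.

For $\e=0$, equation \eqref{eq:EL} says that the \emph{characteristics}, that is, the integral curves of $u^\perp$, have constant curvature. This was used by Golovaty, Sternberg and Venkatraman \cite{GSV19} to construct critical points out of circular arcs. Such a construction need not produce a Lipschitz map. Consider, for $|x_1|<1$, the field
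\begin{align}\label{eq:wall}
u^\wall(x)=\Big(1-|x_1|,\ \sign(x_1)\sqrt{2|x_1|-x_1^2}\Big)\,.
\end{align}
On each side of the line $\{x_1=0\}$, its characteristics are arcs of unit circles tangent to that line. It is continuous, but $\dv u^\wall=-\sign x_1$ jumps and $|\nabla u^\wall|\sim(2|x_1|)^{-1/2}$. We refer to such a singularity as a \emph{wall}.

We will show that walls do occur in limits of minimizers with smooth boundary data, and that no such limit $u_*$ is more singular than \eqref{eq:wall}:
\[
u_*\in C^{1/2}(\overline\Omega)\,,\qquad\nabla u_*\in L^{2,\infty}(\Omega)\,,\qquad\dv u_*\in L^\infty(\Omega)\cap BV_\loc(\Omega)\,.
\]
The corresponding estimates hold uniformly in $\e$, and they require neither minimality nor stability.

\subsection{Uniform regularity: interior estimates}

Our main result is the following.

\begin{theorem}\label{t:int}
Let $0<\e\le1$ and let $u$ be an equilibrium in $\Omega$ with $E_0(u)\le A$. Then
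\begin{align}\label{eq:sup}
|\dv u(x)|+\sqrt\e\,|\curl u(x)|\le C_0\frac{1+A}{\dist(x,\partial\Omega)}\qquad\forall x\in\Omega\,,
\end{align}
where $C_0$ is an absolute constant. Moreover, for every $\Omega'\subset\subset\Omega$ there is a constant $C=C(\Omega',\Omega,A)$, independent of $\e$, such that
\begin{align}
&|u(x)-u(y)|\le C|x-y|^{\frac12}\qquad\forall x,y\in\Omega'\,,\label{eq:holder}\\
&\big|\{x\in\Omega'\colon|\nabla u(x)|>\tau\}\big|\le C\tau^{-2}\qquad\forall\tau>0\,,\label{eq:weak}\\
&\int_{\Omega'}|\nabla\dv u|\,dx\le C\,.\label{eq:bv}
\end{align}
\end{theorem}

In particular, equilibria are bounded in $W^{1,p}_\loc$ for all $p<2$, although the weight of the curl in \eqref{eq:E} tends to zero.

\subsection{Estimates up to the boundary}

The next result needs no convexity of $\Omega$, and allows the characteristics to be tangent to $\partial\Omega$.

\begin{theorem}\label{t:bdry}
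Let $g\in C^\infty(\partial\Omega;\mathbb S^1)$ and $0<\e\le1$. Let $u\in C^\infty(\overline\Omega;\mathbb S^1)$ be an equilibrium with $u=g$ on $\partial\Omega$ and $E_0(u)\le A$. There is $C=C(\Omega,g,A)$ such that $e_\e(u)\le C$ in $\overline\Omega$, the estimates \eqref{eq:holder} and \eqref{eq:weak} hold with $\Omega'=\Omega$, and
\begin{align}\label{eq:log}
\int_\Omega|\nabla u|^2\,dx\le C\log(2/\e)\,.
\end{align}
\end{theorem}

\subsection{Structure of the limit maps}

The uniform estimates justify the description by circular arcs. Given a continuous unit field $u$ with $\dv u\in L^\infty_\loc$ and a point $x$, let $k=\dv u(x)$, and let $\gamma_x$ be the circle or line defined by
\[
\gamma_x(0)=x\,,\qquad\gamma_x'(t)=e^{ikt}u^\perp(x)\,.
\]
We say that $x$ is \emph{$\ell$-regular} if $\gamma_x$ is a characteristic for $|t|\le\ell$, that is, if $u(\gamma_x(t))=e^{ikt}u(x)$ for these $t$.

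\begin{theorem}\label{t:lim}
Let $\e_k\to0$, and let $u_k$ be equilibria for $\e=\e_k$ with $E_0(u_k)\le A$. Along a subsequence, $u_k\to u_*$ locally uniformly, and
\[
\dv u_k\to\dv u_*\,,\quad e_{\e_k}(u_k)\to(\dv u_*)^2\qquad\text{in }L^p_\loc(\Omega)\text{ for all }p<\infty\,.
\]
The limit has the following properties.
\begin{itemize}
\item[(i)] $u_*\in C^{1/2}_\loc(\Omega;\mathbb S^1)$, $\nabla u_*\in L^{2,\infty}_\loc(\Omega)$ and $\dv u_*\in L^\infty_\loc\cap BV_\loc(\Omega)$.
\item[(ii)] $u_*^\perp\cdot\nabla\dv u_*=0$ as a measure. In particular, $u_*$ is normal to the countably rectifiable jump set of $\dv u_*$ at $\mathcal H^1$-almost every point of that set.
\item[(iii)] For $\Omega'\subset\subset\Omega$ and small $\ell>0$, the points of $\Omega'$ which are not $\ell$-regular form a set of measure at most $C(\Omega',\Omega,A)\,\ell^2$.
\end{itemize}
\end{theorem}

\subsection{Minimizers, and optimality of the estimates}

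Fix $g\in C^\infty(\partial\Omega;\mathbb S^1)$ of total degree zero, so that the class $H^1_g$ of maps in $H^1(\Omega;\mathbb S^1)$ with trace $g$ is not empty. Set
\begin{align*}
m_\e&=\min\{E_\e(u)\colon u\in H^1_g\}\,,\\
m_0&=\inf\{E_0(v)\colon v\in W^{\frac12,4}(\Omega;\mathbb S^1),\ \dv v\in L^2(\Omega),\ v=g\text{ on }\partial\Omega\}\,.
\end{align*}

\begin{theorem}\label{t:min}
Every sequence of minimizers of $E_{\e_k}$ in $H^1_g$, with $\e_k\to0$, has a subsequence converging uniformly on $\overline\Omega$. Its limit $u_*$ attains the infimum $m_0$, has the properties (i)--(iii) above, and satisfies
\[
u_*\in C^{1/2}(\overline\Omega)\,,\qquad\nabla u_*\in L^{2,\infty}(\Omega)\,,\qquad\dv u_*\in L^\infty(\Omega)\,.
\]
Moreover, for $0<\e\le1$,
\begin{align}\label{eq:rate}
0\le m_\e-m_0\le C(\Omega,g)\,\e\log(2/\e)\,.
\end{align}
\end{theorem}

One example shows that these conclusions are sharp.

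\begin{proposition}\label{p:sharp}
There are a smooth simply connected domain $\Omega$ which meets $\{x_1=0\}$, and $g\in C^\infty(\partial\Omega;\mathbb S^1)$, for which the minimizers converge uniformly to $u^\wall$ and
\[
\liminf_{\e\to0}\frac{m_\e-m_0}{\e|\log\e|}\ge\mathcal H^1(\Omega\cap\{x_1=0\})>0\,.
\]
\end{proposition}

Thus the exponent $1/2$ in \eqref{eq:holder} cannot be raised, weak $L^2$ cannot be replaced by $L^2$ in \eqref{eq:weak}, and $L^1$ cannot be replaced by $L^p$, $p>1$, in \eqref{eq:bv}. The orders $\ell^2$ in Theorem~\ref{t:lim} and $\e|\log\e|$ in \eqref{eq:rate} are attained as well. We do not identify the coefficient of $\e|\log\e|$ for general data, and we make no claim about uniqueness of $u_*$ or about the optimal dependence on $A$ in \eqref{eq:sup}.

\subsection{A hidden symmetry, and related work}

For $\e=1$ the phase of an equilibrium is harmonic, and \eqref{eq:EL} is conformally invariant. Our starting point is that invariance under M\"obius transformations survives for all $\e$. Geometrically, the two terms of \eqref{eq:EL} are derivatives of the curvatures of two orthogonal families of curves, and the derivative of the curvature is the basic covariant of inversive geometry \cite{CS90}. We have not found this symmetry of \eqref{eq:EL} in the literature. It lets us localize by passing to the hyperbolic metric of a disc, whereas a generic cut-off creates errors which are not controlled as $\e\to0$.

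The closest earlier results concern special solutions, or assume a gradient bound. Venkatraman \cite{Ven26} determined the optimal zero-homogeneous vortex profiles for all elastic constants. In that one-dimensional problem he found square-root singularities in the degenerate limit, convergence in $W^{1,p}$ for $p<2$, and an error bound of order $\e|\log\e|$. For small phases, $E_0$ is modelled on the intrinsic Dirichlet energy of graphs in the Heisenberg group. Young \cite{Young} constructed minimizers of that energy with singularities like \eqref{eq:wall}, including branching walls and infinite families of walls. His examples suggest that one should not expect $u_*$ to be piecewise smooth. Capogna, Citti and Manfredini \cite{CCM09} and Barbieri and Citti \cite{BC11} proved uniform higher regularity for similar regularizations of sub-Riemannian minimal graphs, assuming a uniform Lipschitz bound. In our setting that assumption fails, by Proposition~\ref{p:sharp}.

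\subsection{Plan of the article}

The M\"obius invariance and the basic identities are derived in \S\ref{s:mob}. The estimates \eqref{eq:sup} and \eqref{eq:holder} are proved in \S\ref{s:int}, and their global versions in \S\ref{s:bdry}. The weak $L^2$ bound is obtained in \S\ref{s:weak}, which completes Theorem~\ref{t:bdry}, and \eqref{eq:bv} in \S\ref{s:bv}, which completes Theorem~\ref{t:int}. Theorems~\ref{t:lim} and~\ref{t:min} are proved in \S\ref{s:lim}, and Proposition~\ref{p:sharp} in Appendix~\ref{a:wall}. No constant below depends on $\e$, and those implicit in $\lesssim$ are absolute.

\section{M\"obius invariance and maximum principles}\label{s:mob}

Let $u$ be an equilibrium, written locally as $u=e^{i\theta}$. We use the vector fields
\[
X=u^\perp\cdot\nabla\,,\qquad Y=u\cdot\nabla\,,
\]
and denote the splay and the bend by
\[
s=\dv u=X\theta\,,\qquad b=\curl u=-\dv u^\perp=Y\theta\,.
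\]
Then $|\nabla u|^2=s^2+b^2$. From $Xu=su^\perp$ and $Yu=bu^\perp$ we get $[X,Y]=sX+bY$. Applying this bracket to $\theta$, we find that the system
\begin{align}\label{eq:sys}
\begin{aligned}
&[X,Y]=sX+bY\,,\qquad Xs+\e Yb=0\,,\\
&Xb-Ys=N\,,\qquad\text{where }N=s^2+b^2+\kappa\,,
\end{aligned}
\end{align}
holds with $\kappa=0$. The last equation is the classical compatibility condition between splay and bend on a surface of curvature $\kappa$, see \cite{NE18}.

\subsection{Change of metric}

\begin{proposition}\label{p:mob}
Let $\eta$ be a function with $\nabla^2\eta=cI$ for a constant $c$. On $\{\eta>0\}$, the quantities
\[
X_\eta=\eta X\,,\qquad Y_\eta=\eta Y\,,\qquad s_\eta=\eta s-Y\eta\,,\qquad b_\eta=\eta b+X\eta
\]
satisfy \eqref{eq:sys} with the constant $\kappa=2c\eta-|\nabla\eta|^2$. Moreover, if $f$ is a holomorphic M\"obius map, the field $\tilde u$ defined away from the pole by $\tilde u\circ f=(f'/|f'|)\,u$ is an equilibrium.
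\end{proposition}

\begin{proof}
The bracket relation is immediate. The assumption on $\eta$ gives
\begin{align*}
&XY\eta=sX\eta\,,&&YX\eta=-bY\eta\,,\\
&X^2\eta=c-sY\eta\,,&&Y^2\eta=c+bX\eta\,.
\end{align*}
The first line yields $Xs_\eta=\eta Xs$ and $Yb_\eta=\eta Yb$, hence the second equation in \eqref{eq:sys}. The second line yields
\begin{align*}
\eta(Xb_\eta-Ys_\eta)&=\eta^2(s^2+b^2)+2\eta(bX\eta-sY\eta)+2c\eta\\
&=s_\eta^2+b_\eta^2+\kappa\,.
\end{align*}
If $f$ is a M\"obius map, then $\eta=1/|f'|$ is the squared modulus of an affine holomorphic function, so its Hessian has the required form. The map $f$ sends $X_\eta,Y_\eta$ to the vector fields associated with $\tilde u$. The bracket relation then identifies $s_\eta$ and $b_\eta$ with $(\dv\tilde u)\circ f$ and $(\curl\tilde u)\circ f$. Hence $\tilde u$ solves \eqref{eq:EL}.
\end{proof}

\subsection{Second order identities}

To a solution of \eqref{eq:sys} with constant $\kappa$ we associate
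\begin{align*}
&\cL=X^2+\e Y^2-3bX+3\e sY\,,\qquad|\D f|^2=(Xf)^2+\e(Yf)^2\,,\\
&J=Xb\,Ys-Xs\,Yb\,.
\end{align*}

\begin{lemma}\label{l:id}
We have
\begin{align}
&\cL s=-\e Ns\,,\qquad\cL b=-Nb\,,\label{eq:L}\\
&J=|\D b|^2-N\,Xb\,,\qquad\e J=|\D s|^2+\e N\,Ys\,,\label{eq:J}\\
&\tfrac12\cL(s^2+\e b^2)=2\e J+\e\kappa N\,.\label{eq:LW}
\end{align}
\end{lemma}

\begin{proof}
Differentiating the equations in \eqref{eq:sys} and commuting $X$ with $Y$, we find
\begin{align*}
X^2s&=-\e(YXb+sXb+bYb)\\
&=-\e Y^2s-3\e sYs-3\e bYb-\e Ns\,,\\
X^2b&=YXs+sXs+bYs+XN\\
&=-\e Y^2b-3\e sYb+3bXb-Nb\,.
\end{align*}
Since $\e Yb=-Xs$, this is \eqref{eq:L}. The identities \eqref{eq:J} follow by eliminating from $J$ the derivatives of $s$, or those of $b$. Finally,
\begin{align*}
\tfrac12\cL(s^2+\e b^2)&=-\e N(s^2+b^2)+|\D s|^2+\e|\D b|^2\\
&=-\e N(N-\kappa)+2\e J+\e N(Xb-Ys)\,,
\end{align*}
which is \eqref{eq:LW}.
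\end{proof}

\subsection{Maximum principles}

As in \cite[Appendix~B]{BGLS}, one-dimensional equilibria are described by the function
\[
F_\e(t)=\int_0^t\sqrt{\sin^2r+\e\cos^2r}\,dr\,,\qquad0<F_\e'\le1\,,\quad|F_\e''|\le1\,.
\]
For $\alpha,\lambda,c\in\R$, the relation
\begin{align}\label{eq:1D}
F_\e(\theta-\alpha)=\lambda\,x\cdot e^{i\alpha}+c
\end{align}
defines a phase which depends on one variable and has $e_\e(e^{i\theta})=\lambda^2$. It is an equilibrium, because for functions of one variable $\theta'(Xs+\e Yb)=\frac12(s^2+\e b^2)'$.

\begin{lemma}\label{l:max}
Let $U$ be a bounded open set and $u\in C^1(\overline U;\mathbb S^1)$ an equilibrium in $U$. Then $e_\e(u)$ attains its maximum on $\partial U$. If $u$ has a continuous phase $\theta$ on $\overline U$, then each function
\[
F_\e(\theta-\alpha)-\lambda\,x\cdot e^{i\alpha}\,,\qquad\alpha,\lambda\in\R\,,
\]
attains its maximum and its minimum on $\partial U$. In particular so does $\theta$.
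\end{lemma}

\begin{proof}
Let $W=s^2+\e b^2$. Expanding the right-hand side shows that
\[
2WJ=(bYs-sYb)XW+(sXb-bXs)YW\,.
\]
On $\{W>0\}$, identity \eqref{eq:LW} with $\kappa=0$ is therefore a linear elliptic equation for $W$ without zeroth order term. The strong maximum principle gives the first claim.

In terms of the phase, \eqref{eq:EL} is the quasilinear elliptic equation
\[
\nabla^2\theta(u^\perp,u^\perp)+\e\nabla^2\theta(u,u)=(1-\e)(u^\perp\cdot\nabla\theta)(u\cdot\nabla\theta)\,.
\]
Two ordered solutions which touch at an interior point coincide on the connected component of that point, again by the strong maximum principle. If the function in the statement attains its maximum or minimum $c$ inside $U$, we apply this to $\theta$ and to the solution \eqref{eq:1D}.
\end{proof}

\section{Interior bound on the energy density}\label{s:int}

This section contains the proofs of \eqref{eq:sup} and \eqref{eq:holder}. The first has three ingredients:
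\begin{itemize}
\item A Bernstein argument in the hyperbolic disc bounds $e_\e(u)$ wherever the phase has small oscillation.
\item A definite oscillation of the phase costs a definite amount of splay.
\item By Lemma~\ref{l:max}, large values of $e_\e(u)$ propagate along a connected set, so this cost has to be paid many times.
\end{itemize}

\subsection{Phases with small oscillation}

\begin{proposition}\label{p:bern}
There is an absolute constant $\omega\in(0,1)$ such that, if $u=e^{i\theta}$ is an equilibrium near $\overline B_r$ and $\osc_{B_r}\theta\le\omega$, then $\sqrt{e_\e(u)}(0)\le22/r$.
\end{proposition}

\begin{proof}
By scaling we take $r=1$. We apply Proposition~\ref{p:mob} with $\eta=(1-|x|^2)/2$, for which $\kappa=-1$. \emph{In this proof only}, $X,Y,s,b$ stand for $X_\eta,Y_\eta,s_\eta,b_\eta$. The functions $s,b$ are continuous on $\overline B_1$, and $s^2+b^2=1$ on $\partial B_1$. Let $M=\max_{\overline B_1}|s|$.

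\medskip\noindent{\it Step 1: We have $\e b^2\le6M^2+4$.}
Consider a maximum point of $P=2s^2+\e b^2$. The claim follows if this point lies on $\partial B_1$, or if $\e b^2\le4s^2+4$ there. Otherwise, at this point $\e b^2>4s^2+4$, hence $N\ge5s^2+3$, and
\[
2sXs+\e bXb=0\,,\qquad2sYs+\e bYb=0\,.
\]
As $b\ne0$, these relations give $J=0$. The second one reads $2sYs=bXs$, so the first one gives $4s^2Ys=-\e b^2(N+Ys)$. Thus
\[
Ys=-\frac{\e b^2}{4s^2+\e b^2}N\le-\frac N2\,.
\]
By Lemma~\ref{l:id},
\[
\tfrac12\cL P=-\e N-\e Ns^2+|\D s|^2=\e N(-1-s^2-Ys)>0\,,
\]
which is impossible at an interior maximum.

\medskip\noindent{\it Step 2: We have $M<4$.}
Fix $\Lambda\ge1$ such that
\begin{align}\label{eq:Lambda}
\frac{t^3}{48}-6t^2+\frac\Lambda2>0\qquad\forall t\ge0\,,
\end{align}
and set $\omega=1/(8\Lambda)$. Suppose that $M\ge4$. Replacing $u$ with $-u$ if necessary, we may assume $\max s=M$. Define
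\[
P=s-\frac\e{24}R+\e\Lambda M\vartheta^2\,,\qquad R=\sqrt{M^2+b^2}\,,\qquad\vartheta=\theta-\theta(0)\,.
\]
Step~1 gives $\e R\le3M$, and $\Lambda\vartheta^2\le1/8$. At a maximum point of $P$ we thus have $s\ge3M/4$. This point is interior, and the rest of the computation takes place there.

Since $s^2-1\ge M^2/2$, we have $R^2/2\le N\le R^2$. The phase satisfies
\begin{align*}
&X\theta=s+u\cdot\nabla\eta\,,\qquad Y\theta=b-u^\perp\cdot\nabla\eta\,,\\
&X^2\theta+\e Y^2\theta=(u^\perp\cdot\nabla\eta)X\theta+\e(u\cdot\nabla\eta)Y\theta\,,
\end{align*}
the last identity being \eqref{eq:EL}. As $|\nabla\eta|\le1$, we deduce
\[
M/2\le X\theta\le2M\,,\qquad|Y\theta|\le2R\,,\qquad|\cL\theta|\le16MR\,,
\]
and therefore
\begin{align}\label{eq:Ltheta}
\Lambda M\cL(\vartheta^2)=2\Lambda M\big(|\D\theta|^2+\vartheta\cL\theta\big)\ge\frac\Lambda2M^3-4M^2R\,.
\end{align}
Next let $a=b/(24R)$ and $h=2\Lambda M\vartheta$, so that $|a|\le1/24$ and $|h|\le M/4$. The conditions $XP=YP=0$ read
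\[
Xs=\e(aXb-hX\theta)\,,\qquad Ys=\e(aYb-hY\theta)\,.
\]
Combined with \eqref{eq:sys}, they give
\[
Yb=hX\theta-aXb\,,\qquad(1+\e a^2)Xb=N+\e h(aX\theta-Y\theta)\,.
\]
Hence $|Xb|\le2R^2$, $|Yb|\le R^2$ and $|\D b|^2\le5R^4$. Using \eqref{eq:L} and $b^2=R^2-M^2$, we obtain
\begin{align}\label{eq:LR}
\cL R=-\frac{Nb^2}R+\frac{M^2}{R^3}|\D b|^2\le-\frac{R^3}2+6M^2R\,.
\end{align}
Finally $\cL s=-\e Ns\ge-\e MR^2$. Together with \eqref{eq:Ltheta}, \eqref{eq:LR} and $M\le R$, this yields
\[
0\ge\frac1\e\cL P\ge\frac{R^3}{48}-6MR^2+\frac\Lambda2M^3\,,
\]
in contradiction with \eqref{eq:Lambda}.

\medskip
The two steps give $s^2+\e b^2\le116$. At the origin $\eta=1/2$ and $\nabla\eta=0$, so $e_\e(u)(0)\le464<22^2$.
\end{proof}

\subsection{The cost of an oscillation}

From now on $X,Y,s,b$ have their Euclidean meaning, and $N=s^2+b^2$. The next lemma uses the fact that, when the splay is small, the set $\{\theta>t\}$ is almost invariant in the direction $ie^{it}$. This is the geometric content of the kinetic formulations in \cite{RS03,BGLS}.

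\begin{lemma}\label{l:osc}
There are absolute constants $K\ge4$ and $c_0>0$ such that, if $u=e^{i\theta}$ is an equilibrium in $B_{Kr}$ and $\osc_{B_r}\theta>\omega$, then $\int_{B_{Kr}}s^2\,dx\ge c_0$.
\end{lemma}

\begin{proof}
Take $r=1$ and $K=4+6/\sin(\omega/3)$. There are $a\in\R$ and $x_\pm\in B_1$ with $\theta(x_-)<a$ and $\theta(x_+)>a+\omega$. Let $V_-$ and $V_+$ be the components of $B_3\cap\{\theta<a\}$ and $B_3\cap\{\theta>a+\omega\}$ which contain these points. By Lemma~\ref{l:max}, neither is contained in $B_2$. So there are $y_\pm\in V_\pm$ with $|y_\pm-x_\pm|\ge1$. Set
\[
I_-=(a,a+\omega/3)\,,\qquad I_+=(a+2\omega/3,a+\omega)\,.
\]
We claim that for at least one of the two signs, every line $x+\R\,ie^{it}$ with $x\in V_\pm$ and $t\in I_\pm$ meets $\Sigma_t=B_K\cap\{\theta=t\}$. Otherwise there are $t_\pm\in I_\pm$ and two such lines, with $\theta>t_+$ on the intersection of the first one with $B_K$, and $\theta<t_-$ on that of the second. Both lines meet $B_3$, and their angle lies between $\omega/3$ and $1$. They thus cross inside $B_K$, which is absurd since $t_-<t_+$.

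Fix this sign, and let $t\in I_\pm$. The orthogonal projection of $\Sigma_t$ on $\R e^{it}$ contains that of the connected set $V_\pm$, so its measure is at least $|(y_\pm-x_\pm)\cdot e^{it}|$. If $t$ is a regular value and $n$ is the unit normal to $\Sigma_t$, this measure is at most $\int_{\Sigma_t}|ie^{it}\cdot n|\,d\mathcal H^1$. By the coarea formula,
\begin{align*}
\int_{B_K}|s|\,dx&=\int_\R\int_{\Sigma_t}|ie^{it}\cdot n|\,d\mathcal H^1dt\\
&\ge\int_{I_\pm}|(y_\pm-x_\pm)\cdot e^{it}|\,dt\gtrsim\omega^2\,.
\end{align*}
We conclude with the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of \eqref{eq:sup}]
After translation and scaling, it suffices to show that $\sqrt{e_\e(u)}(0)\lesssim1+A$ when $B_1\subset\Omega$. Write $\sqrt{e_\e(u)}(0)=23/r$. We may assume $Kr\le1/8$. By Lemma~\ref{l:max}, the component of $B_1\cap\{\sqrt{e_\e(u)}>22/r\}$ which contains $0$ is not contained in $B_{1/2}$. It thus contains points $x_j$ with $|x_j|=2jKr$, for all integers $0\le j\le1/(4Kr)$. The balls $B_{Kr}(x_j)$ are disjoint and lie in $B_1$. By Proposition~\ref{p:bern} and Lemma~\ref{l:osc}, each contributes at least $c_0$ to $E_0(u)$. Hence $A\ge c_0/(4Kr)$.
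\end{proof}

\subsection{H\"older continuity}

Two disjoint curves of bounded curvature which come close to each other must be almost parallel. This gives the following lemma, whose counterpart for balance laws with bounded source is well known, see \cite{BCS15}.

\begin{lemma}\label{l:holder}
Let $u=e^{i\theta}$ be a Lipschitz unit field on $B_{1/M}$, with $\theta$ continuous and $|\dv u|\le M$ a.e. Then
\[
|\theta(y)-\theta(0)|\le11\sqrt{M|y|}\qquad\text{for }|y|\le10^{-3}/M\,.
\]
\end{lemma}

\begin{proof}
We may assume $M=1$ and $u^\perp(0)=\mathbf e_1$. The flow of $u^\perp$ is locally bi-Lipschitz, so $\theta$ is $1$-Lipschitz along almost every characteristic, and then along all of them by continuity.

Let $|y|\le10^{-3}$, and assume first that $\phi=\theta(y)-\theta(0)$ satisfies $|\phi|\le1/2$. The characteristics through $0$ and $y$ contain graphs of functions $h_0,h_1$ over $|x_1-y_1|\le1/4$, with $|h_j''|\le(\cos1)^{-3}\le7$. These graphs are disjoint or equal, so $h=h_1-h_0$ does not change sign. Taylor's formula then gives
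\[
t\,|h'(y_1)|\le|h(y_1)|+7t^2\qquad\text{for }0<t\le1/4\,.
\]
We have $|h(y_1)|\le2|y|$ and $|h'(y_1)|\ge|\phi|-7|y|$. Choosing $t=\sqrt{|y|}$, we find $|\phi|\le11\sqrt{|y|}<1/2$. By continuity along rays from the origin, the assumption $|\phi|\le1/2$ is therefore always satisfied.
\end{proof}

Estimate \eqref{eq:holder} follows from \eqref{eq:sup}, Lemma~\ref{l:holder} and $|u|=1$.

\section{The energy density at the boundary}\label{s:bdry}

Here we obtain the first two estimates of Theorem~\ref{t:bdry}. We adapt the classical barrier argument based on the bounded slope condition \cite{GT}. The solutions \eqref{eq:1D} replace affine functions, and an inversion supplies the convexity.

\begin{proposition}\label{p:bdry}
Under the assumptions of Theorem~\ref{t:bdry}, we have $e_\e(u)\le C$ in $\overline\Omega$, and \eqref{eq:holder} holds with $\Omega'=\Omega$.
\end{proposition}

\begin{proof}
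Constants may depend on $\Omega,g,A$. Let $M=1+\max_{\overline\Omega}\sqrt{e_\e(u)}$. By Lemma~\ref{l:max} the maximum is attained at some $x_0\in\partial\Omega$. Fix a smooth $\mathbb S^1$-valued extension $\bar g$ of $g$ to a neighborhood of $\partial\Omega$, and extend $u$ by $\bar g$ outside $\Omega$. The extended field is Lipschitz, with divergence bounded by $CM$. In view of Lemma~\ref{l:holder}, it is enough to prove $M\le C$.

Choose $r_0>0$ and finitely many simply connected Lipschitz subdomains of $\Omega$ such that, for every $x\in\partial\Omega$, the set $\partial\Omega\cap\overline B_{r_0}(x)$ is an arc and $\Omega\cap B_{r_0}(x)$ lies in one of the subdomains. Let $U$ be such a subdomain for $x_0$. Let $\theta$ be a phase of $u$ on $\overline U$, and $O=\osc_U\theta$.

\medskip\noindent{\it Step 1: We have $O\le C\sqrt M$.}
The matrix $2u^\perp\otimes u^\perp-I$ is a periodic function of $\theta$ with mean zero, so it has a bounded primitive $H(\theta)$. Thus
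\[
\nabla\theta=2su^\perp-\dv[H(\theta)]
\]
is bounded in $H^{-1}(U)$. Ne\v cas' inequality \cite{Necas} on a bounded Lipschitz domain states that $\|\theta-\bar\theta\|_{L^2(U)}\le C\|\nabla\theta\|_{H^{-1}(U)}$, where $\bar\theta$ is the mean of $\theta$. Hence $\|\theta-\bar\theta\|_{L^2(U)}\le C$.

Any $x,y\in U$ are joined in $U$ by a path of length at most $C|x-y|$. Cutting it into pieces of length $c/M$ and using Lemma~\ref{l:holder}, we get $|\theta(x)-\theta(y)|\le C(1+M|x-y|)$. Averaging over $y\in U\cap B_\varrho(x)$, with $\varrho\le1$, gives
\[
|\theta(x)-\bar\theta|\le C(1+M\varrho+\varrho^{-1})\,,
\]
and we choose $\varrho=M^{-1/2}$.

\medskip\noindent{\it Step 2: We have $M\le C(1+O)$.}
There is a disc of fixed radius which is exterior to $\Omega$ and tangent to it at $x_0$. Let $f$ be the M\"obius map which sends its center to $\infty$, its exterior onto $B_1(\mathbf e_1)$, and $x_0$ to $0$. On $\overline\Omega$ and its image, the derivatives of $f$ and $f^{-1}$ are bounded independently of $x_0$. We replace $u$ by the equilibrium $\tilde u$ of Proposition~\ref{p:mob}. By the formulas for $s_\eta$ and $b_\eta$, it suffices to prove $\sqrt{e_\e(\tilde u)}(0)\le C(1+O)$.

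We drop the tildes and work in $V=f(\Omega\cap B_{r_0}(x_0))$. In this set $|x|^2\le2x_1$, and the new phase has oscillation at most $O+C$. The inner normal at $0$ is $\mathbf e_1$. Put $\theta_0=\theta(0)$ and $p=\partial_2\theta(0)$, so that $|p|\le C$. Then
\[
|\theta(x)-\theta_0-px_2|\le C(1+O)|x|^2\qquad\forall x\in\partial V\,.
\]
Indeed, on the image of $\partial\Omega$ this follows from the smoothness of the data, and on the rest of $\partial V$ we have $|x|\ge1/C$. Since $|F_\e'|,|F_\e''|\le1$, there is $L=C(1+O)\ge|p|$ such that, for all $\alpha\in\R$,
\begin{align}\label{eq:slope}
\big|F_\e(\theta-\alpha)-F_\e(\theta_0-\alpha)-pF_\e'(\theta_0-\alpha)x_2\big|\le Lx_1\quad\text{on }\partial V\,.
\end{align}
Let $\lambda_\pm=\pm2L$. The intermediate value theorem provides $\alpha_\pm\in[-\frac\pi6,\frac\pi6]$ such that $\lambda_\pm\sin\alpha_\pm=pF_\e'(\theta_0-\alpha_\pm)$. By \eqref{eq:slope}, the functions
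\[
w_\pm=F_\e(\theta-\alpha_\pm)-F_\e(\theta_0-\alpha_\pm)-\lambda_\pm\,x\cdot e^{i\alpha_\pm}
\]
satisfy $\pm w_\pm\le0$ on $\partial V$, hence in $V$ by Lemma~\ref{l:max}. They vanish at $0$, so $\pm\partial_1w_\pm(0)\le0$. This means that $\nabla\theta(0)$ lies on the segment joining the vectors
\[
\xi_\pm=\frac{\lambda_\pm e^{i\alpha_\pm}}{F_\e'(\theta_0-\alpha_\pm)}\,,
\]
whose second components are both equal to $p$. The convex function $\xi\mapsto(u^\perp(0)\cdot\xi)^2+\e(u(0)\cdot\xi)^2$ takes the value $4L^2$ at $\xi_\pm$. Therefore $e_\e(u)(0)\le4L^2$.

\medskip
The two steps give $M\le C(1+\sqrt M)$, hence $M\le C$.
\end{proof}

\section{Control of the full gradient}\label{s:weak}

So far we only know that $|b|\le C/\sqrt\e$. We now show that $\tau\int_{\{|b|>\tau\}}|b|\,dx$ is almost nonincreasing in $\tau$, and deduce \eqref{eq:weak}. Two cases are treated together:
\begin{itemize}
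\item[(I)] $u$ is as in Theorem~\ref{t:int}, and $\zeta=\zeta_0^{12}$ with $\zeta_0\in C_c^\infty(\Omega;[0,1])$;
\item[(II)] $u$ is as in Theorem~\ref{t:bdry}, and $\zeta\equiv1$.
\end{itemize}
Constants may depend on $\Omega$, $A$, and $\zeta_0$ or $g$. In both cases $s^2+\e b^2\le M^2$ on $\supp\zeta$, for a constant $M\ge1$.

We will use the formally self-adjoint operator
\[
\Delta_uf=\dv(Xf\,u^\perp+\e Yf\,u)=X^2f+\e Y^2f-bXf+\e sYf\,.
\]
In case (I) we have $|\nabla\zeta|+|\nabla^2\zeta|\le C\zeta^{5/6}$. Since $X^2\zeta=\nabla^2\zeta(u^\perp,u^\perp)-sY\zeta$ and $Y^2\zeta=\nabla^2\zeta(u,u)+bX\zeta$, it follows that
\begin{align}\label{eq:cutoff}
|\Delta_u\zeta+bX\zeta|\le C\zeta^{5/6}\,.
\end{align}

\subsection{Two identities on the level sets of the bend}

For $\tau>0$ let $\Omega_\tau=\Omega\cap\{|b|>\tau\}$, $\Gamma_\tau=\partial\Omega\cap\{|b|>\tau\}$ in case (II), and
\[
G(\tau)=\int_{\Omega_\tau}\zeta|b|\,dx\,.
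\]
By Sard's theorem, almost every $\tau$ is a regular value of $|b|$, and in case (II) also of its restriction to $\partial\Omega$. For these $\tau$, let $\mu_\tau$ be the measure $\zeta|\nabla b|^{-1}\mathcal H^1$ on $\{|b|=\tau\}$, and define $\beta_1,\beta_2$ by
\begin{align}\label{eq:beta}
\int Xb\,d\mu_\tau=G(\tau)+\beta_1(\tau)\,,\qquad\int J\,d\mu_\tau=\beta_2(\tau)\,.
\end{align}

\begin{lemma}\label{l:beta}
In case (I), for a.e.\ $\tau>0$,
\begin{align}\label{eq:betaI}
|\beta_1(\tau)|\le C\int_{\Omega_\tau}\zeta^{\frac56}dx\,,\qquad|\beta_2(\tau)|\le C(1+\tau)\int_{\Omega_\tau}(1+|b|)\zeta^{\frac56}dx\,.
\end{align}
In both cases there is a constant $\tau_0\ge1$ such that
\begin{align}\label{eq:err}
\int_{\tau_0}^\infty\Big(|\beta_1|+\frac{|\beta_2|}{\tau^2}\Big)d\tau\le C\Big(1+\int_\Omega\zeta|b|^{\frac32}dx\Big)^{\frac56}\,.
\end{align}
\end{lemma}

\begin{proof}
Write $\sigma=\sign b$, and let $\nu$ be the outer normal to $\partial\Omega$. For a smooth vector field $Z$, the divergence theorem gives
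\[
\int Z\cdot\nabla b\,d\mu_\tau=-\int_{\Omega_\tau}\sigma\dv(\zeta Z)\,dx+\int_{\Gamma_\tau}\sigma Z\cdot\nu\,d\mathcal H^1\,,
\]
where the last term is present only in case (II). We apply this to $Z=u^\perp$, whose divergence is $-b$, and to the divergence-free field $Z=\nabla^\perp s=Ys\,u^\perp-Xs\,u$, for which $Z\cdot\nabla b=J$.

\medskip\noindent{\it Case (I).}
The first choice gives $\beta_1=-\int_{\Omega_\tau}\sigma X\zeta\,dx$. By \eqref{eq:sys},
\[
\nabla^\perp s\cdot\nabla\zeta=Xb\,X\zeta+\e Yb\,Y\zeta-NX\zeta\,.
\]
After an integration by parts, the second choice thus gives
\[
\beta_2=\int_{\Omega_\tau}\big[(|b|-\tau)\Delta_u\zeta+\sigma NX\zeta\big]dx\,.
\]
When we insert \eqref{eq:cutoff}, the terms quadratic in $b$ cancel, because
\[
\sigma N-b(|b|-\tau)=\sigma(s^2+\tau|b|)\,.
\]
This proves \eqref{eq:betaI}. With $\tau_0=1$, the left-hand side of \eqref{eq:err} is then at most
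\[
C\int_\Omega\zeta^{\frac56}|b|(1+\log_+|b|)\,dx\le C\int_\Omega\zeta^{\frac56}(1+|b|^{\frac54})\,dx\,,
\]
and H\"older's inequality gives \eqref{eq:err}.

\medskip\noindent{\it Case (II).}
Let $\mathbf t$ be the unit tangent to $\partial\Omega$, and denote derivatives along it by a prime. The functions $a=g\cdot\mathbf t$, $c=g^\perp\cdot\mathbf t$ and $k=g^\perp\cdot g'$ depend only on the data, and
\[
k=\mathbf t\cdot\nabla\theta=sc+ba\,.
\]
Hence $|a||b|\le C_1$ on $\partial\Omega$. Take $\tau\ge\tau_0=1+2C_1$. On $\Gamma_\tau$ we have $|a|\le C_1/\tau\le1/2$ and $|c|\ge1/2$. As $|u^\perp\cdot\nu|=|a|$, we get
\[
\int_{\tau_0}^\infty|\beta_1|\,d\tau\le\int_{\partial\Omega}|a||b|\,d\mathcal H^1\le C\,.
\]
Next, $|\beta_2|=|\int_{\Gamma_\tau}(\sigma s)'\,d\mathcal H^1|$, and on $\Gamma_\tau$
\[
\sigma s=\sigma\frac kc-\tau\frac ac-(|b|-\tau)\frac ac\,.
\]
The last term vanishes at the endpoints of $\Gamma_\tau$, so its derivative integrates to zero. Since $c=\pm\sqrt{1-a^2}$, we infer
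\[
|\beta_2|\le C+C\tau\int_{\{|a|\le C_1/\tau\}}|a'|\,d\mathcal H^1\,.
\]
If $a_t$ is the truncation of $a$ at the levels $\pm t$, then
\[
\int_{\{|a|\le t\}}(a')^2\,d\mathcal H^1=-\int_{\partial\Omega}a_t\,a''\,d\mathcal H^1\le Ct\,.
\]
Thus $|\beta_2|\le C\sqrt\tau$, and the left-hand side of \eqref{eq:err} is bounded.
\end{proof}

\subsection{Proof of the weak $L^2$ estimate}

\begin{proposition}\label{p:weak}
In both cases, $G(\tau)\le C/(1+\tau)$ for all $\tau\ge0$.
\end{proposition}

\begin{proof}
For a regular value $\tau$, set
\[
m=\int d\mu_\tau\,,\qquad Q=\int|\D b|^2\,d\mu_\tau\,,\qquad n=\sqrt{\tau^2+M^2}\,.
\]
On the support of $\mu_\tau$ we have $0\le N\le n^2$. So \eqref{eq:J}, \eqref{eq:beta} and the Cauchy--Schwarz inequality give $Q\le n^2\sqrt{mQ}+|\beta_2|$. Multiplying by $m$ and solving the quadratic inequality, we find $\sqrt{mQ}\le n^2m+|\beta_2|/n^2$. The first identity in \eqref{eq:beta} now yields
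\[
G\le\sqrt{mQ}+|\beta_1|\le n^2m+|\beta_1|+\frac{|\beta_2|}{\tau^2}\,.
\]
On the other hand $G$ is nonincreasing and right-continuous, and by the coarea formula $G'\le-\tau m$ in the sense of measures. Therefore
\[
(nG)'=\frac\tau nG+nG'\le|\beta_1|+\frac{|\beta_2|}{\tau^2}\,.
\]
Let $T=\sup_{\tau\ge\tau_0}\tau G(\tau)$ and $I=\int\zeta|b|^{3/2}dx$. Both are finite, since $b$ is bounded on $\supp\zeta$. Integrating the last inequality and using \eqref{eq:err} and $G(\tau_0)\le CI^{2/3}$, we obtain $T\le C(1+I)^{5/6}$. Conversely, $G(0)\le\tau_0|\Omega|+T$, so that
\[
I=\frac12\int_0^\infty\tau^{-\frac12}G(\tau)\,d\tau\le C(1+T)\,.
\]
Hence $T\le C$ and $G(0)\le C$.
\end{proof}

As $|\nabla u|\le M+|b|$, Proposition~\ref{p:weak} implies \eqref{eq:weak}, in the interior and up to the boundary. Since $|b|\le M/\sqrt\e$, it also implies
\begin{align}\label{eq:b2}
\int_\Omega\zeta b^2\,dx=\int_0^{M/\sqrt\e}G(\tau)\,d\tau\le C\log(2/\e)\,.
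\end{align}
This gives \eqref{eq:log} and completes the proof of Theorem~\ref{t:bdry}.

The same identities control some second derivatives.

\begin{corollary}\label{c:second}
In the setting of Theorem~\ref{t:int} we have, for all $\tau\ge1$,
\begin{align}
&\int_{\Omega'\cap\{\tau\le|b|<2\tau\}}|\D b|\,dx\le C\,,\label{eq:shell}\\
&\int_{\Omega'}\frac{|\D b|^2}{(1+|b|)^4}+\frac{|\D b|}{1+|b|}\,dx\le C\,,\label{eq:weighted}\\
&\int_{\Omega'}|Xs|+\sqrt\e\,|Ys|\,dx\le C\sqrt\e\log(2/\e)\,.\label{eq:Xs}
\end{align}
\end{corollary}

\begin{proof}
Take $\zeta=1$ on $\Omega'$. By \eqref{eq:betaI}, and by \eqref{eq:weak} applied on $\supp\zeta$, we have $|\beta_2|\le C$ almost everywhere. Since $J=0$ wherever $\nabla b=0$, the coarea formula gives
\[
\int_{\{|b|<\tau\}}\zeta J\,dx=\int_0^\tau\beta_2(t)\,dt\le C\tau\,.
\]
By \eqref{eq:J} we have $|\D b|^2\le2J+N^2$. Using \eqref{eq:weak} to estimate the integral of $N^2$, we deduce
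\[
\int_{\Omega'\cap\{|b|<\tau\}}|\D b|^2\,dx\le C\tau^2\qquad\forall\tau\ge1\,.
\]
Together with \eqref{eq:weak} and the Cauchy--Schwarz inequality, this gives \eqref{eq:shell}. Summing over dyadic values of $\tau\le M/\sqrt\e$ gives \eqref{eq:weighted}, as well as $\int_{\Omega'}|\D b|\,dx\le C\log(2/\e)$. Finally, \eqref{eq:Xs} follows from \eqref{eq:b2} and the bounds $|Xs|\le\sqrt\e\,|\D b|$ and $|Ys|\le|\D b|+N$.
\end{proof}

\section{Variation of the divergence}\label{s:bv}

To prove \eqref{eq:bv} we must remove the logarithm from the bound on $Ys$ in \eqref{eq:Xs}. We do so with a complex function which plays the role of a holomorphic Hopf differential. The argument is modelled on the Bochner formula for harmonic maps between surfaces \cite{SY78}; compare also the harmonic Gauss map of \cite{Dan11}.

\begin{lemma}\label{l:hopf}
The function $h=2Xb-N+2i\sqrt\e\,Yb$ satisfies $|h|^2=N^2+4J$, and
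\[
\Delta_u\log|h|=2(1-\e)(Ys+s^2)\qquad\text{on }\{h\ne0\}\,.
\]
\end{lemma}

\begin{proof}
The first claim follows from \eqref{eq:J}. Write $\delta=\sqrt\e$ and $h=q+ip$, and note that $q=Xb+Ys$. By \eqref{eq:L} and \eqref{eq:sys},
\begin{align*}
Xq+\delta Yp&=2(X^2b+\e Y^2b)-XN=2bq-2\delta sp\,,\\
Xp-\delta Yq&=2\delta[X,Y]b+\delta YN=2\delta sq+2bp\,.
\end{align*}
In other words, $(X-i\delta Y)h=2(b+i\delta s)h$. Writing locally $h=e^{l+i\phi}$, this becomes $Xl=2b-\delta Y\phi$ and $\delta Yl=X\phi-2\delta s$. Hence
\[
Xl\,u^\perp+\e Yl\,u=2bu^\perp-2\e su-\delta\nabla^\perp\phi\,.
\]
We take the divergence and use $\dv(bu^\perp)=\dv(su)=Ys+s^2$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:bv}]
Let $\zeta$ and $M$ be as in case (I) of \S\ref{s:weak}, with $\zeta=1$ on $\Omega'$. We work on $\supp\zeta$, and apply Corollary~\ref{c:second} on a neighborhood of that set. Let $R=\sqrt{M^2+b^2}$, so that $0\le R^2-N\le M^2$. By \eqref{eq:L},
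\[
\Delta_ub=b(2Xb-N)-2\e sYb\,,
\]
and therefore
\[
\Delta_u\log R^2=\frac{2b^2}{R^2}(2Xb-N)-\frac{4\e sb\,Yb}{R^2}-\frac{2|\D b|^2}{R^2}+\frac{4M^2|\D b|^2}{R^4}\,.
\]
In the third term we insert $|\D b|^2=J+NXb$. Both $b^2/R^2$ and $N/R^2$ equal $1+O(R^{-2})$, and $\e|sb\,Yb|\le M^2|\D b|$. Recalling that $Xb-N=Ys$, we find
\[
\Delta_u\log R^2=2Ys-\frac{2J}{R^2}+O\Big(1+\frac{|\D b|^2}{R^4}\Big)\,.
\]
By Lemma~\ref{l:hopf}, the function $w=\log(|h|/R^2)\in[-\infty,\infty)$ satisfies, on $\{h\ne0\}$,
\[
\Delta_uw\ge\frac{2J}{R^2}-f\,,\qquad f=2\e|Ys|+C\Big(1+\frac{|\D b|^2}{R^4}\Big)\,.
\]
Moreover $\int\zeta f\,dx\le C$, by \eqref{eq:weighted} and \eqref{eq:Xs}.

Let $\chi$ be a smooth convex function which vanishes on $(-\infty,0]$ and has $0\le\chi'\le1$. Then $\chi(w)$ is smooth, also near the zeros of $h$, and $\Delta_u\chi(w)\ge\chi'(w)\Delta_uw$. We integrate against $\zeta$ and let $\chi'$ tend to $\mathbf 1_{(0,\infty)}$, to obtain
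\[
\int_{\{w>0\}}\zeta\frac{2J}{R^2}\,dx\le C+\int w_+|\Delta_u\zeta|\,dx\,.
\]
Since $|h|\le2|\D b|+R^2$, we have $w_+\le2|\D b|/R^2$. Also $|\Delta_u\zeta|\le CR$ by \eqref{eq:cutoff}. The last integral is thus bounded, thanks to \eqref{eq:weighted}.

On $\{w>0\}$ we have $4J=|h|^2-N^2>0$, while on $\{w\le0\}$ we have $4J\le R^4-N^2\le2M^2R^2$. We conclude that
\begin{align}\label{eq:Jplus}
\int\zeta\frac{J_+}{R^2}\,dx\le C\,.
\end{align}
Where $Ys>0$, the second identity in \eqref{eq:J} gives
\[
J\ge(Ys)^2+N\,Ys\ge R^2\,Ys-M^4/4\,.
\]
So \eqref{eq:Jplus} bounds $\int\zeta(Ys)_+\,dx$. The integral $\int\zeta\,Ys\,dx=-\int s\dv(\zeta u)\,dx$ is bounded as well, hence $\int\zeta|Ys|\,dx\le C$. Since $Xs$ is controlled by \eqref{eq:Xs}, this proves \eqref{eq:bv} and completes the proof of Theorem~\ref{t:int}.
\end{proof}

\section{Passing to the limit}\label{s:lim}

\subsection{Limits of equilibria}

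\begin{proof}[Proof of Theorem~\ref{t:lim}]
We write $s_k,b_k,X_k$ for the objects associated with $u_k$. By Theorem~\ref{t:int}, a subsequence of $(u_k)$ converges locally uniformly, and weakly in $W^{1,3/2}_\loc$. The sequence $(s_k)$ is bounded in $L^\infty_\loc\cap W^{1,1}_\loc$, so it converges in $L^p_\loc$ for all $p<\infty$, and we may assume that it converges almost everywhere. The functions $\e_kb_k^2$ are locally bounded, and tend to $0$ in $L^1_\loc$ by \eqref{eq:b2}. This proves the convergence statements. Property (i) follows by lower semicontinuity.

We have $u_k^\perp\to u_*^\perp$ locally uniformly, and $\nabla s_k\to\nabla\dv u_*$ locally weakly as measures. By \eqref{eq:Xs}, $u_k^\perp\cdot\nabla s_k\to0$ in $L^1_\loc$. Hence $u_*^\perp\cdot\nabla\dv u_*=0$. Restricting this measure to the jump set gives the rest of (ii).

To prove (iii), fix $\Omega'\subset\subset\Omega''\subset\subset\Omega$ and $\ell<\min(1,\dist(\Omega',\partial\Omega''))$, and set $\tau=1/\ell$. Let $\Phi^k_t$ be the flow of $u_k^\perp$. For $|t|\le\ell$, let $S^k_t$ be the set of $x\in\Omega'$ such that $|b_k|<2\tau$ on the trajectory of $x$ between the times $0$ and $t$. As $\dv u_k^\perp=-b_k$, the Jacobian of $\Phi^k_t$ is at least $e^{-2}$ on $S^k_t$. For every measurable $f\ge0$ we thus have
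\begin{align}\label{eq:flow}
\int_{\Omega'}\int_{-\ell}^\ell\mathbf 1_{S^k_t}(x)f(\Phi^k_t(x))\,dt\,dx\le2e^2\ell\int_{\Omega''}f\,dx\,.
\end{align}
Let $S^k=S^k_\ell\cap S^k_{-\ell}$, and first choose $f=|X_kb_k|\mathbf 1_{\{\tau\le|b_k|<2\tau\}}$. If $x\in\Omega'\setminus S^k$ and $|b_k(x)|\le\tau$, then $|b_k|$ passes from $\tau$ to $2\tau$ along the trajectory, and the inner integral in \eqref{eq:flow} is at least $\tau$. From \eqref{eq:weak} and \eqref{eq:shell} we deduce
\[
|\Omega'\setminus S^k|\le\frac C{\tau^2}+\frac{C\ell}\tau\le C\ell^2\,.
\]
By Fatou's lemma, the set $S$ of points which belong to infinitely many $S^k$ also satisfies $|\Omega'\setminus S|\le C\ell^2$, and this remains true along any subsequence.

Next choose $f=|X_ks_k|$. By \eqref{eq:Xs} and \eqref{eq:flow}, along a subsequence,
\[
\mathbf 1_{S^k}(x)\int_{-\ell}^\ell\Big|\frac d{dt}s_k(\Phi^k_t(x))\Big|\,dt\to0\qquad\text{for a.e. }x\in\Omega'\,.
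\]
We define $S$ using this subsequence. For almost every $x\in S$, along the indices for which $x\in S^k$, we get $s_k(\Phi^k_t(x))\to\dv u_*(x)$ uniformly for $|t|\le\ell$. Along the flow, $u_k$ solves $\dot u_k=is_ku_k$. Hence
\[
u_k(\Phi^k_t(x))\to e^{it\dv u_*(x)}u_*(x)\qquad\text{and}\qquad\Phi^k_t(x)\to\gamma_x(t)\,.
\]
Since $u_k\to u_*$ locally uniformly, $x$ is $\ell$-regular.
\end{proof}

\subsection{Limits of minimizers}

We first check that the recovery sequences of \cite{BGLS} can be made to respect the boundary condition.

\begin{lemma}\label{l:inf}
We have $m_0=\inf_{H^1_g}E_0=\lim_{\e\to0}m_\e$.
\end{lemma}

\begin{proof}
The second equality is clear, and $m_0\le\inf_{H^1_g}E_0$ because $H^1(\Omega)\subset W^{1/2,4}(\Omega)$. Let $v$ be a competitor for $m_0$. Extend it to a slightly larger smooth domain $\widetilde\Omega$ by a smooth $\mathbb S^1$-valued extension $\bar g$ of $g$. As the traces agree, the extended field belongs to $W^{1/2,4}(\widetilde\Omega)$ and has square-integrable divergence. Let $\rho_\delta$ be a mollifier supported in $B_\delta$. For such a field, \cite[Proposition~4.1 and Lemma~4.3]{BGLS} state that $v_\delta=(v*\rho_\delta)/|v*\rho_\delta|$ is $C^1$ on $\widetilde\Omega_\delta=\{x\in\widetilde\Omega\colon\dist(x,\partial\widetilde\Omega)>\delta\}$ for small $\delta$, and that
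\[
\int_{\widetilde\Omega_\delta}(\dv v_\delta-\dv v)^2+\delta|\nabla v_\delta|^2\,dx\to0\qquad\text{as }\delta\to0\,.
\]
Extend the outer normal $\nu$ smoothly to $\overline\Omega$, and let $\Psi_\delta(x)=x+2\delta\nu(x)$. On $\partial\Omega$, the map $v_\delta\circ\Psi_\delta$ only involves values of $\bar g$. It can therefore be written there as $e^{-i\psi_\delta}g$, with $\|\psi_\delta\|_{C^1(\overline\Omega)}\le C\delta$. The map $w_\delta=e^{i\psi_\delta}\,v_\delta\circ\Psi_\delta$ belongs to $H^1_g$ and satisfies
\[
|\dv w_\delta-(\dv v_\delta)\circ\Psi_\delta|\le C\delta\big(1+|\nabla v_\delta|\circ\Psi_\delta\big)\,.
\]
Changing variables, we conclude that $E_0(w_\delta)\to E_0(v)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:min}]
Minimizers $u_\e$ satisfy $E_0(u_\e)\le m_1$, so Theorems~\ref{t:bdry} and~\ref{t:lim} apply. They give the uniform convergence of a subsequence and all the stated regularity properties of $u_*$. Since the energy densities are uniformly bounded on $\Omega$, they also give $E_0(u_*)=\lim m_{\e_k}$, which is $m_0$ by Lemma~\ref{l:inf}. Moreover $u_*\in C^{1/2}\cap W^{1,3/2}(\Omega)$, so
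\[
\int_{\Omega\cap(\Omega-y)}|u_*(x+y)-u_*(x)|^4\,dx\le C|y|^{\frac54+\frac32}\,.
\]
The exponent is larger than $2$, hence $u_*\in W^{1/2,4}(\Omega)$, and $u_*$ attains $m_0$.

Finally, using $u_{\e/2}$ as a competitor for $m_\e$ and applying \eqref{eq:log}, we find
\[
0\le m_\e-m_{\e/2}\le\frac\e2\int_\Omega(\curl u_{\e/2})^2\,dx\le C\e\log(2/\e)\,.
\]
Summing this inequality over $\e,\e/2,\e/4,\dots$ gives \eqref{eq:rate}.
\end{proof}

\begin{appendices}

\section{A minimizing wall}\label{a:wall}

The lower bound in the following proof uses the same calibration as \cite[Appendix~B]{BGLS}.

\begin{proof}[Proof of Proposition~\ref{p:sharp}]
The phase of \eqref{eq:wall} is
\[
\theta^\wall(x)=F_0^{-1}(x_1)=2\sign(x_1)\arcsin\sqrt{|x_1|/2}\,,
\]
where $F_0(t)=\int_0^t|\sin r|\,dr$. Let $\Omega\subset\subset\{|x_1|<1\}$ be bounded by a smooth Jordan curve which meets $\{x_1=0\}$ at exactly two points. Near each such point $(0,y)$, we take this curve to be the graph
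\[
x_1=\sign(x_2-y)\,e^{-1/|x_2-y|}\,.
\]
Then $\Omega$ contains the open segment between the two points. Since $\sign(t)e^{-1/(2|t|)}$ is smooth, the restriction $g$ of $u^\wall$ to $\partial\Omega$ is smooth, and it has degree zero.

Let $u_\e=e^{i\theta}$ be a minimizer, with $\theta=\theta^\wall$ on $\partial\Omega$. We have $0\le F_\e'-F_0'\le\sqrt\e$. Lemma~\ref{l:max} therefore gives $|\theta|\le\pi/2$ and $|F_\e(\theta)-x_1|\le\frac\pi2\sqrt\e$ in $\Omega$. Thus $|F_0(\theta)-x_1|\le\pi\sqrt\e$, and $u_\e\to u^\wall$ uniformly. By Theorem~\ref{t:min}, $m_0=E_0(u^\wall)=|\Omega|$.

Now set $\Xi(t)=(F_\e(t),-F_\e'(t))$. A direct computation and the Cauchy--Schwarz inequality give
\[
\dv[\Xi(\theta)]=\frac{-s\sin\theta+\e b\cos\theta}{F_\e'(\theta)}\le\sqrt{e_\e(u_\e)}\le\frac{1+e_\e(u_\e)}2\,.
\]
The integral of the left-hand side depends only on the boundary values, so it can be computed with $\theta^\wall\in W^{1,1}(\Omega)$ in place of $\theta$. We obtain
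\[
m_\e-m_0\ge2\int_\Omega\Big(\sqrt{1+\e\cot^2\theta^\wall}-1\Big)\,dx\,.
\]
Since $\cot^2\theta^\wall\sim1/(2|x_1|)$ as $x_1\to0$, the right-hand side is equivalent to $\mathcal H^1(\Omega\cap\{x_1=0\})\,\e|\log\e|$ as $\e\to0$.
\end{proof}

\end{appendices}

\end{document}
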